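\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bb}{\mathbf b}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wi}{\omega^{\rm in}}
\newcommand{\wo}{\omega^{\rm out}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Stretched vortices in biaxial strain]{Nonlinear metastability and sharp
lifetime of stretched vortices in biaxial strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a straight vortex of circulation Reynolds number $\alpha$ in a uniform
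strain which extends both its axis and one transverse direction. Formal and
numerical studies by Moffatt, Kida and Ohkitani and by Prochazka and Pullin
predict that such a vortex decays, but only through an exponentially slow
leakage. We prove this prediction for columnar solutions of the Navier--Stokes
equations and determine the exponential rate. For every strain ratio
$\lambda>1$ and every $\vartheta\in(0,1)$, a perturbed Gaussian vortex keeps its
shape while its circulation falls from $\alpha$ to $\vartheta\alpha$, and this
takes a time $\exp((V_*(\lambda)+o(1))\alpha)$. The constant $V_*(\lambda)>0$ is
the least action needed to carry a particle from a strained point vortex to a
stagnation point. The proof extends to the Gaussian vortex the radially weighted
enhanced dissipation estimate that An, He and Li found for Taylor--Couette flow,
and couples it to large deviation estimates for the leaked vorticity.
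\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Since the work of Burgers \cite{Bu}, the thin tubes of intense vorticity seen in
turbulence have been modelled by a straight vortex in a uniform strain.
Simulations show that the strain in turbulence is usually \emph{biaxial}: two of
its three principal rates are positive \cite{AKKG}.

We consider solutions of the three-dimensional Navier--Stokes equations, with
viscosity $\nu$, whose velocity has the form
\[
\gamma\Big(-\frac{1+\lambda}2x_1,\,-\frac{1-\lambda}2x_2,\,x_3\Big)
+(u_1,u_2,0)(t,x_1,x_2),\qquad \gamma>0,\quad\lambda\ge0 .
\]
Measure time in units of $1/\gamma$ and length in units of $\sqrt{\nu/\gamma}$.
The axial vorticity then solves
\begin{equation}\label{NS}
\partial_t\omega+\nabla\cdot\big((u-Bx)\omega\big)=\Delta\omega,\qquad
u=\frac{x^\perp}{2\pi|x|^2}*\omega,\qquad x\in\R^2,
\end{equation}
where $B=\operatorname{diag}(\frac{1+\lambda}2,\frac{1-\lambda}2)$ and
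$x^\perp=(-x_2,x_1)$. The conserved quantity $\alpha=\int\omega\,dx$ is the
circulation Reynolds number. The linear semigroup is a Gaussian convolution
composed with a linear change of variables. The usual fixed point argument and
the maximum principle therefore give a unique global solution for data in
$L^1\cap L^\infty$.

\subsection{Stretched vortices}
For $\lambda=0$, equation \eqref{NS} has the steady Burgers vortex $\alpha G$,
with velocity $\alpha v^G$, where
\[
G=\frac1{4\pi}e^{-|x|^2/4},\qquad
v^G=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4}\big).
\]
It is globally stable as a solution of \eqref{NS} \cite{GW1}, and locally stable
in three dimensions \cite{GM}. For $0<\lambda<1$ the strain still compresses
both transverse directions. Steady asymmetric vortices were computed by Robinson
and Saffman \cite{RS}. They were constructed by Gallay and Wayne \cite{GW2} for
part of this range, and by Maekawa \cite{Ma1,Ma2} for all of it. For large
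$\alpha$ they are close to $\alpha G+\bar w$, where $\bar w$ is an elliptical
correction independent of $\alpha$; see Lemma \ref{corr}.

\subsection{Survival in biaxial strain at high Reynolds number}
For $\lambda>1$ the strain carries vorticity to infinity along the $x_2$ axis.
Moffatt, Kida and Ohkitani \cite{MKO} argued that no steady vortex exists, but
that a vortex with large $\alpha$ nevertheless survives for a very long time.
Prochazka and Pullin \cite{PP} computed such quasi-steady states. For
$1\ll\lambda\ll\alpha$ they proposed, on formal grounds, a leakage rate whose
exponential factor is $\exp(-\alpha/(4\pi e\lambda))$.

We know of no rigorous result on this question. The constructions in
\cite{GW2,Ma1,Ma2} rely on the confinement which is lost at $\lambda=1$. Planar
vortices strained by an external flow or by other vortices have been studied in
\cite{Ga1,DoG,DG,DD}, on time spans which are at most a power of the Reynolds
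number. Enhanced dissipation at the Gaussian vortex was established, without
asymmetric strain, by Li, Wei and Zhang \cite{LWZ} and by Gallay \cite{Ga2}.

\subsection{Main theorems}
At distance $\sqrt\alpha$ from the vortex, the rotation and the strain are
comparable. In the variable $y=x/\sqrt\alpha$ the velocity is close to
\begin{equation}\label{bdef}
b(y)=\frac{y^\perp}{2\pi|y|^2}-By .
\end{equation}
For $\lambda>1$ this field has exactly two zeros $\pm y_*$, and
$|y_*|^2=1/(\pi\sqrt{\lambda^2-1})$. The \emph{action} of an absolutely
continuous path $\gamma$ in $\R^2\setminus\{0\}$ is
$I(\gamma)=\frac14\int|\dot\gamma-b(\gamma)|^2dt$. Set
\begin{equation}\label{Vdef}
V(y)=\inf\{I(\gamma):\gamma(-\infty)=0,\ \gamma(0)=y\},\qquad
V_*=V_*(\lambda)=V(\pm y_*).
\end{equation}
Lemma \ref{flow} shows that $1/(320\lambda)\le V_*<\infty$. In words, our result
is the following.

\begin{theorem}\label{T0}
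In a biaxial strain, the Gaussian vortex is nonlinearly metastable. The time it
needs to lose any fixed fraction of its circulation is
$\exp((V_*+o(1))\alpha)$ as $\alpha\to\infty$.
\end{theorem}

We now give the precise statements, beginning with the linear one. Let
$X=L^2(\R^2,G^{-1}dx)$, and let $r,\theta$ be polar coordinates. Put
\[
s=\frac{r^2}4,\qquad \Omega=\frac{1-e^{-s}}s,\qquad
\mu=-r\partial_r\Omega=\frac{2e^{-s}(e^s-1-s)}s\approx\min(r^2,r^{-2}).
\]
Let $\cL=\Delta+\frac x2\cdot\nabla+1$ and
$\Lambda w=v^G\cdot\nabla w+v\cdot\nabla G$, where $v$ is the velocity of $w$.

\begin{theorem}\label{T1}
There are absolute constants $C,\alpha_0$ with the following property. Let
$\alpha\ge\alpha_0$ and $\tau\in\R$. Let $w\in X$ belong to the domain of $\cL$,
with zero angular mean and $\int xw\,dx=0$. Then
\[
\alpha^{2/3}\|\mu^{1/2}w\|_X\le C\|\mu^{-1/2}(\cL-\alpha\Lambda-i\tau)w\|_X .
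\]
\end{theorem}

The next theorem is the main result.

\begin{theorem}\label{T2}
Fix $\lambda>1$ and $\vartheta\in(0,1)$. There are $\alpha_0,C,c>0$ with the
following property. Let $\alpha\ge\alpha_0$, and let $\omega$ solve \eqref{NS}
with $\omega(0)=\omega_0=\alpha G+w_0$, where
\begin{equation}\label{data}
\int w_0\,dx=0,\quad\int xw_0\,dx=0,\quad\|w_0\|_X\le\alpha^{1/8},\quad
\|w_0\|_{L^\infty}\le\alpha .
\end{equation}
Then there are $T\in(0,\infty)$ and Lipschitz functions $Z:[0,T]\to\R^2$ and
$\beta:[0,T]\to[\vartheta\alpha,2\alpha]$, with $\beta(0)=\alpha$,
$\beta(T)=\vartheta\alpha$ and $|\dot\beta|\le e^{-c\alpha}$, such that for
$0\le t\le T$
\begin{equation}\label{shape}
\big\|\omega(t,Z(t)+\cdot)-\beta(t)G-\bar w\big\|_{(L^1\cap L^2)(|x_2|\le\alpha)}
\le C(1+\|w_0\|_X)e^{-ct}+C\alpha^{-1/3}.
\end{equation}
Moreover, uniformly in $w_0$,
\begin{equation}\label{life}
\lim_{\alpha\to\infty}\frac{\log T}\alpha=V_*(\lambda).
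\end{equation}
\end{theorem}

Before the time scale \eqref{life}, the description holds in the whole plane,
with the initial circulation.

\begin{theorem}\label{T3}
In the setting of Theorem \ref{T2}, let $v_0<V_*$. If $\alpha$ is large enough,
then for $0\le t\le e^{v_0\alpha}$
\[
\big\|\omega(t,Z(t)+\cdot)-\alpha G-\bar w\big\|_{L^1(\R^2)}
\le C(1+\|w_0\|_X)e^{-ct}+C\alpha^{-1/3}.
\]
\end{theorem}

\begin{remark}
No sign or symmetry is assumed for $w_0$. The limit \eqref{life} does not depend
on $\vartheta$, so on the logarithmic time scale the collapse is abrupt. We do
not treat the case $\lambda=1$, the prefactor of $T$, or perturbations which
depend on $x_3$. We have no closed formula for $V_*$.
\end{remark}

\subsection{Obstacles, new ingredients and outline of the proof}

\subsubsection{Weighted resolvent estimates}
The strain is not a small perturbation of $\cL$, so only the rotation can
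control it. For Taylor--Couette flow with angular velocity $A_0+B_0r^{-2}$, An,
He and Li \cite{AHL} proved the resolvent estimate
\[
\nu^{1/3}|kB_0|^{2/3}\|w/r\|_{L^2}\le C\|rF\|_{L^2}
\]
for the $k$-th angular mode, with a constant independent of the outer radius.
They also diagonalized the radial Laplacian by sines in $\log r$. These two
ideas are our starting point. Outside its core the Gaussian vortex is such a
flow and $\mu^{1/2}\approx1/r$, so Theorem \ref{T1} is the analogue of their
estimate.

The new obstacle is the nonlocal part of $\Lambda$. We show that its effect is
dominated in the commutator with $\partial/\partial\log r$, for all modes at
once. A Fourier multiplier in $\log r$ then gives a Lyapunov functional. The
method of positive commutators is due to Mourre \cite{Mo} and was applied to
shear flows in \cite{GNRS}. Multipliers of our type appear for Couette flow in
\cite{BVW,BHIW}. The unweighted resolvent bound, of order $\alpha^{-1/3}$, is
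the theorem of \cite{LWZ}.

\subsubsection{Enhanced dissipation in the core}
At radius $r$ the enhanced dissipation has rate $\alpha^{2/3}r^{-2}$, while the
strain makes the Gaussian norm grow at rate $r^2$. To reach
$r\approx\sqrt\alpha$ we bend the weight along the strained streamlines, in the
spirit of \cite{Ga1,DG}. This creates errors of order one in the core. They all
involve the nonradial part of the solution, and enhanced dissipation absorbs
them.

\subsubsection{Leakage and recapture}
Over the time $T$ the leaked vorticity acquires a mass comparable to $\alpha$,
so it is not a small remainder. We split the solution by means of absorbing
potentials, as in the factorization method of \cite{GMM}. Vorticity leaves the
inner part at radius $\eta\sqrt\alpha$, and is handed back when it returns near
the axis. An outer particle returns or escapes within a time $e^{o(\alpha)}$.
Hence the outer part stays exponentially small near the vortex for its whole
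life.

\subsubsection{The lifetime}
Once the velocity is known, a fluid particle is a diffusion with drift close to
$b$ and noise of size $\alpha^{-1/2}$. The constant $V_*$ is its exit cost in
the sense of Freidlin and Wentzell \cite{FW}. Our drift is singular and time
dependent, so we prove the estimates that we need.

\section{\textbf{Derivation of the perturbative system}}\label{S2}

From now on $\lambda>1$ and $\vartheta$ are fixed, $\sigma=(\lambda-1)/2$, and
$\alpha$ is large. The constants $C,c$ do not depend on $\alpha$, $t$ or $w_0$.

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and product,
$\la r\ra=(1+r^2)^{1/2}$, and $f_\perp$ for $f$ minus its angular mean. Let
$\|f\|_*^2=\|\nabla f\|^2+\|rf\|^2$. Then $\|f\|+\|f_\perp/r\|\le C\|f\|_*$.
Splitting the plane at $r=1$ gives
\begin{equation}\label{interp}
\|f_\perp\|^2\le C\|\mu^{1/2}f_\perp\|\,\|f\|_* .
\end{equation}
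On functions of zero angular mean let $K=(-\Delta)^{-1}$, so that
$\|\nabla Kg\|\le\|rg\|$. If $v$ is the velocity of $w$, then $w_\perp$ has
velocity $v_\perp=(\partial_2,-\partial_1)Kw_\perp$, and
$x\cdot v=\partial_\theta Kw_\perp$. With $h=e^{-s/2}$ we have
\begin{equation}\label{conj}
\begin{gathered}
h^{-1}\cL h=-L,\qquad L=-\Delta+\tfrac{r^2}{16}-\tfrac12,\\
h^{-1}\Lambda h=\tfrac1{8\pi}\partial_\theta H,\qquad
Hf=\Omega f_\perp-hK(hf_\perp).
\end{gathered}
\end{equation}
The operator $\partial_\theta H$ is skew-symmetric. The harmonic oscillator $L$
is nonnegative with kernel spanned by $h$, so
\begin{equation}\label{coer}
\la Lf,f\ra\ge c_0\|f\|_*^2-C|\la f,h\ra|^2
\end{equation}
for an absolute constant $c_0>0$. Finally we write $-Bx=S-x/2$, with
$S=\frac\lambda2(-x_1,x_2)$.

The following correction is that of \cite{MKO,GW2}.

\begin{lemma}\label{corr}
There is a smooth function $\bar w$, equal to a radial function times
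$\sin2\theta$, such that $\Lambda\bar w=-S\cdot\nabla G$. Each derivative of
$e^s\bar w$ grows at most polynomially, and the velocity $\bar v$ of $\bar w$ is
bounded. The function $\cR_0=\cL\bar w-(S+\bar v)\cdot\nabla\bar w$ has zero
angular mean.
\end{lemma}

\begin{proof}
The stream function of $S$ is $\psi_S=-\frac\lambda2x_1x_2$. It suffices to
solve
\[
-\Delta\bar\psi=\bar w=\Omega^{-1}e^{-s}(\bar\psi+\psi_S).
\]
We have $r^2\Omega^{-1}e^{-s}=4s^2/(e^s-1)\le3.1<4$, because
$e^s-1\ge s+s^2/2+s^3/6$. So the problem is coercive on the mode $\sin2\theta$
and has a bounded solution. Elliptic regularity gives the other bounds. Since
$\bar w$ and $\bar\psi+\psi_S$ are radial multiples of $\sin2\theta$, their
Poisson bracket is a radial multiple of $\sin4\theta$.
\end{proof}

Let $\eta\in(0,1)$ be a small constant, to be fixed in Section \ref{S4}. Let
$\chi_0$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and
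to $0$ on $[2,\infty)$. Put
\[
R=\eta\sqrt\alpha,\qquad\chi=\chi_0(r/R),\qquad
\kappa=\lambda(1-\chi)r^2,\qquad\iota=\1_{\{r\le R/10\}} .
\]
We define the centre of the vortex by the globally Lipschitz equation
\[
\dot Z=-BZ+U,\qquad
U=\frac\lambda{\vartheta\alpha}\int x\chi(x)\,\omega(t,Z+x)\,dx,\qquad Z(0)=0 .
\]
Henceforth $\omega$ and $u$ denote the translates $\omega(t,Z+x)$ and
$u(t,Z+x)$. Then
\[
\partial_t\omega=\cA^*\omega,\qquad
\cA=\Delta+\bb\cdot\nabla,\qquad\bb=u-U-Bx .
\]
We split $\omega=\wi+\wo$, with $\wi(0)=\omega_0$, $\wo(0)=0$ and
\begin{equation}\label{split}
(\partial_t-\cA^*)\wi=-\kappa\wi+\iota\wo,\qquad
(\partial_t-\cA^*)\wo=\kappa\wi-\iota\wo .
\end{equation}
Since $\omega$ is given, this is one linear equation for $\wi/h$. Its form is
bounded for $\|\cdot\|_*$. It satisfies G\aa rding's inequality, because $u-U$
is bounded and $\kappa$ dominates $|S\cdot\nabla s|$ at infinity. By Lions'
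theorem it has a solution which is continuous in $L^2$, with $\|\wi/h\|_*$
locally square integrable in time. This justifies the energy identities below.

Let $\tilde\omega$ solve $\partial_t\tilde\omega=\cA^*\tilde\omega$ with
$\tilde\omega(0)=|\omega_0|$. Kato's inequality in \eqref{split} gives
$|\wi|+|\wo|\le\tilde\omega$. Since $\nabla\cdot\bb=-1$, the maximum principle
and Nash's $L^1$--$L^\infty$ bound (see \cite{CL}) apply on unit time intervals,
with constants independent of the drift. Hence, for all $t\ge0$,
\begin{equation}\label{apriori}
\|\tilde\omega\|_{L^1}\le\alpha+C\alpha^{1/8},\qquad
\|\tilde\omega\|_{L^\infty}\le C\alpha .
\end{equation}
In particular the velocities of $\wi$ and $\wo$ are bounded by $C\alpha$.

Set $\beta=\int\wi dx$ and $w=\wi-\beta G-\bar w$, so that $\int w\,dx=0$. Let
$v$ and $u^{\rm out}$ be the velocities of $w$ and $\wo$, and let
$\mathsf e=u^{\rm out}-U$. By Lemma \ref{corr},
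\begin{equation}\label{weq}
\partial_tw=\cL w-\beta\Lambda w-(S+\bar v+v+\mathsf e)\cdot\nabla w-\kappa w
-v\cdot\nabla\bar w+\cR_0+\cR_1,
\end{equation}
where
$\cR_1=\iota\wo-\dot\beta G-(\kappa+\mathsf e\cdot\nabla)(\beta G+\bar w)$.

We measure the outer part in the norm
\[
N(g)=\int\varpi|g|\,dx,\qquad
\varpi=\min\Big(1,\frac{M\sqrt\alpha}{|x_2|}\Big),\qquad
M=1+\sqrt{2/\sigma}.
\]

\section{\textbf{Weighted resolvent estimates}}\label{S3}

All constants in this section are absolute.

\begin{proposition}\label{mult}
For every large $\ell$ there is a self-adjoint operator $\cM$ on $L^2(\R^2)$,
which preserves real functions, such that
\begin{equation}\label{Mb}
\|\cM f\|\le C\|f_\perp\|,\qquad\|\cM f\|_*\le C\|f\|_*,\qquad
\|\mu^{1/2}\cM f\|\le C\|\mu^{1/2}f_\perp\|,
\end{equation}
and
\begin{equation}\label{Mc}
-\Re\la\partial_\theta Hf,\cM f\ra\ge\frac c\ell\|\mu^{1/2}f_\perp\|^2
-\frac C{\ell^3}\|f\|_*^2-\frac C\ell|\la f,xh\ra|^2 .
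\end{equation}
\end{proposition}

We represent a mode $f_k(r)e^{ik\theta}$, $k\ne0$, by the function $F=rf_k$ of
$\xi=\log r$. This identifies $L^2(r\,dr)$ with $L^2(d\xi)$. When we work on a
single mode, norms refer to $L^2(d\xi)$, and primes and $\partial$ denote
$d/d\xi$. The operator $H$ becomes
\[
H_k=\Omega-pR_kp,\qquad p=rh,\qquad R_k=(k^2-\partial^2)^{-1}.
\]
We have $\mu\approx e^{-2|\xi|}$ and $p'=(1-s)p$, and also
\begin{equation}\label{symb}
|\Omega^{(j)}|\le C\mu\quad(1\le j\le3),\qquad
|p^{(j)}|\le C\mu^{1/2}\quad(0\le j\le3).
\end{equation}

\subsection{Coercivity of the commutator}

\begin{lemma}\label{virial}
The operator $Q_k=-[\partial,H_k]=\mu+p'R_kp+pR_kp'$ satisfies
\[
\la Q_kF,F\ra\ge c\|\mu^{1/2}F\|^2-C\1_{\{|k|=1\}}|\la F,rp\ra|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{symb}, $Q_k$ defines a bounded form on $L^2(\mu\,d\xi)$, and
$F\mapsto\la F,rp\ra$ is continuous on that space. So we may take
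$F\in C_c^\infty$, and we may assume $\la F,rp\ra=0$ when $|k|=1$. With
$\psi=R_k(pF)$,
\begin{equation}\label{Qform}
\la Q_kF,F\ra=\int\mu|F|^2d\xi+2\Re\int(1-s)pF\bar\psi\,d\xi .
\end{equation}

Suppose $|k|\ge2$, and let $\theta_0<1$ be the constant of Lemma \ref{oneD}(i).
We have $\int pF\bar\psi=\int(|\psi'|^2+k^2|\psi|^2)$ and
\[
2s|pF\psi|\le\theta_0\mu|F|^2+\frac2{\theta_0}\,\frac{s^4}{e^s-1-s}|\psi|^2 .
\]
That lemma gives $\la Q_kF,F\ra\ge(1-\theta_0)\|\mu^{1/2}F\|^2$.

Suppose $|k|=1$. Put $j(r)=\int_0^r\rho^2h(\rho)f_k(\rho)\,d\rho$. By the
orthogonality condition, $j$ has compact support in $(0,\infty)$. The function
$\phi=\psi/r$ satisfies $r^3\partial_r\phi=-j$ and vanishes for large $r$. Two
integrations by parts give
\[
\Re\int(1-s)pF\bar\psi\,d\xi=\Re\int(1-s)\,\partial_rj\,\bar\phi\,dr
=\int\frac{1-s}{r^3}|j|^2dr+\int r^3|\phi|^2dr .
\]
With $P=2(e^s-1-s)/s^2$ we have
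$\int\mu|F|^2d\xi=\frac18\int P|\partial_sj|^2ds$. Hence
\[
8\la Q_kF,F\ra\ge\int\Big(P|\partial_sj|^2-\frac{2(s-1)}{s^2}|j|^2\Big)ds .
\]
Since $2(s-1)/s^2\le1/2$, Lemma \ref{oneD}(ii) yields
$\la Q_kF,F\ra\ge(1-\frac8{3\pi})\|\mu^{1/2}F\|^2$.
\end{proof}

\subsection{The multiplier}
Let $m=\arctan(-i\partial/\ell)$. This self-adjoint operator is the convolution
with the principal value of $\frac i{2z}e^{-\ell|z|}$.

\begin{lemma}\label{comm}
If $\ell\ge4$ and $F=(\ell+\partial)\Psi$ with $\Psi\in H^1(\R)$, then
\[
\big|\la i[m,H_k]F,F\ra+\ell\la Q_k\Psi,\Psi\ra\big|\le C\|\mu^{1/2}\Psi\|^2 .
\]
\end{lemma}

\begin{proof}
For a smooth function $g(\xi)$, the operator $i[m,g]$ has kernel
$E(\xi-\zeta)\tilde g(\xi,\zeta)$, where
\[
E(z)=\tfrac12e^{-\ell|z|},\qquad\tilde g=\int_0^1g'(\zeta+t(\xi-\zeta))\,dt .
\]
Since $\ell^2E-E''=\ell\delta_0$, applying
$(\ell-\partial_\xi)(\ell-\partial_\zeta)$ to this kernel gives
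\[
(\ell-\partial)\,i[m,g]\,(\ell+\partial)=\ell g'+T_g .
\]
Here the kernel of $T_g$ is bounded by
$C\ell e^{-\ell|\xi-\zeta|}\sup_{[\xi,\zeta]}(|g''|+|g'''|)$. By \eqref{symb}
and Schur's test, $\mu^{-1/2}T_\Omega\mu^{-1/2}$ and $\mu^{-1/2}T_p$ are
bounded, uniformly in $\ell$. This deals with the term $\Omega$ of $H_k$.

Next, $i[m,pR_kp]$ is the sum of $i[m,p]R_kp$ and its adjoint. Using
$p(\ell+\partial)=(\ell+\partial)p-p'$, we obtain
\[
(\ell-\partial)\,i[m,p]R_kp\,(\ell+\partial)
=(\ell p'+T_p)R_k\big(p-(\ell+\partial)^{-1}p'\big).
\]
We have $\|R_k\|\le1$ and $\|(\ell+\partial)^{-1}\|\le1/\ell$. So the right side
equals $\ell p'R_kp+\mu^{1/2}T'\mu^{1/2}$ with $\|T'\|\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mult}]
Let $\cM$ act as $k^{-1}m$ on the mode $k\ne0$, and as zero on radial functions.
It preserves real functions, because $m$ has an imaginary kernel.

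Let $q$ be one of the weights $e^{\xi}$, $e^{-\xi}$, $e^{-|\xi|}$. The kernel of
$qmq^{-1}-m$ is bounded by $Ce^{-(\ell-1)|z|}$, and that of
$q(\ell+\partial)^{-1}q^{-1}$ by $e^{-(\ell-1)|z|}$. So $m$ and
$\ell(\ell+\partial)^{-1}$ are uniformly bounded on $L^2(q^2d\xi)$. On the mode
$k$, the quantity $\|f\|_*^2$ is comparable to
$\|e^{-\xi}F'\|^2+k^2\|e^{-\xi}F\|^2+\|e^\xi F\|^2$. This proves \eqref{Mb}.

The contribution of the mode $k$ to the left side of \eqref{Mc} is
$-\pi\la i[m,H_k]F,F\ra$. Write $F=(\ell+\partial)\Psi$. Then
\[
\ell|\la\Psi,rp\ra|\le|\la F,rp\ra|+|\la\Psi,(rp)'\ra|
\le|\la F,rp\ra|+C\|\mu^{1/2}\Psi\| .
\]
For large $\ell$, Lemmas \ref{virial} and \ref{comm} therefore give
\[
-\la i[m,H_k]F,F\ra\ge c\ell\|\mu^{1/2}\Psi\|^2
-C\ell^{-1}\1_{\{|k|=1\}}|\la F,rp\ra|^2 .
\]
Finally $F=\ell\Psi+(\ell+\partial)^{-1}F'$ and $\mu^{1/2}\le Ce^{-\xi}$, so
\[
\|\mu^{1/2}F\|\le\ell\|\mu^{1/2}\Psi\|+C\ell^{-1}\|e^{-\xi}F'\| .
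\]
Summing over $k$ proves \eqref{Mc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $f=w/h$ and $g=(L+\frac\alpha{8\pi}\partial_\theta H+i\tau)f$. Put
$z=\|\mu^{1/2}f\|$. Pairing $g$ with $f$ and taking the real part gives
$\|f\|_*^2\le Cz\|\mu^{-1/2}g\|$. Pairing $g$ with $\cM f$, for
$\ell=\alpha^{1/3}$, gives
$\alpha^{2/3}z^2\le C\|f\|_*^2+Cz\|\mu^{-1/2}g\|$. The two bounds imply the
theorem.
\end{proof}

\section{\textbf{Enhanced dissipation in the core}}\label{S4}

\subsection{The weight and the bootstrap assumptions}
Let $a=\beta(t)/(8\pi)$, and define
\[
\Phi=s+\Phi_1,\qquad
\Phi_1=-\frac{\lambda\chi\,(x_1-x_2)^2}{8a\Omega}\le0,\qquad f=e^{\Phi/2}w .
\]
The correction $\Phi_1$ is chosen so that
\begin{equation}\label{cancel}
(a\Omega\partial_\theta+S\cdot\nabla)\Phi
=S\cdot\nabla\Phi_1-\tfrac\lambda4(1-\chi)r^2\cos2\theta .
\end{equation}
As long as $\beta\ge\vartheta\alpha$,
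\begin{equation}\label{Phi1}
|\Phi_1|+r|\nabla\Phi_1|\le C\alpha^{-1}r^2\la r\ra^2\1_{\{r\le2R\}}
\le C\eta^2r^2,
\end{equation}
with $C$ independent of $\eta$. We take $\eta$ so small that $\Phi\ge0.9s$ and
$|\nabla\Phi|\le r$. Then
\begin{equation}\label{close}
|w-hf|\le C\alpha^{-1}e^{-s/3}|f|,\qquad
\|v_\perp\|\le\|rw_\perp\|\le C\|f_\perp\|+C\alpha^{-1}\|f\| .
\end{equation}

In this section we assume that, on a time interval starting at $0$,
\begin{equation}\label{boot}
\beta\ge\vartheta\alpha,\qquad\|f\|\le\alpha^{2/15},\qquad
N(\wo)\le e^{-R^2/20}.
\end{equation}
We write $\varepsilon$ for any quantity bounded by $Ce^{-c\alpha}$.

\begin{lemma}\label{conseq}
Under \eqref{boot} we have
\begin{gather}
\lambda\int_{r\ge R}\la r\ra^3|\wi|\,dx\le e^{-R^2/10},\qquad
\|\bar v+v\|_{L^\infty}\le\alpha^{1/7},\label{tail}\\
|\dot\beta|+\Big|\int xw\,dx\Big|+\|e^{\Phi/2}\cR_1\|\le\varepsilon,\qquad
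|\mathsf e|\le\varepsilon+C\alpha\1_{\{|x_2|>\alpha^2\}}.\label{small}
\end{gather}
\end{lemma}

\begin{proof}
The first bound in \eqref{tail} follows from $|w|\le e^{-0.11r^2}|f|$. For the
second, recall that $\|w\|_{L^1\cap L^2}\le C\alpha^{2/15}$ and
$\|w\|_{L^\infty}\le C\alpha$. Now use
$\|v\|_{L^\infty}\le C_q\|w\|_{L^1\cap L^q}$ with $q>2$ close to $2$.

On $|x_2|\le2\alpha^2$, the function $\wo$ has $L^1$ norm at most
$C\alpha^{3/2}N(\wo)$ and is bounded by $C\alpha$. So this part of $\wo$ has
velocity $\varepsilon$. The remaining part contributes at most $CN(\wo)$ to the
velocity on $|x_2|\le\alpha^2$. Thus $|u^{\rm out}|\le\varepsilon$ there. Also
$|\dot\beta|=|\int(\iota\wo-\kappa\wi)|\le\varepsilon$.

Let $\mathsf m=\int x\wi dx=\int xw\,dx$. By \eqref{tail} and \eqref{boot},
$U=\frac\lambda{\vartheta\alpha}\mathsf m+O(\varepsilon)$. The velocity of $\wi$
integrates to zero against $\wi$, by antisymmetry of the Biot--Savart kernel. So
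\eqref{split} gives
\[
\dot{\mathsf m}=-B\mathsf m-\beta U+O(\varepsilon)
=-\Big(B+\frac{\lambda\beta}{\vartheta\alpha}\Big)\mathsf m+O(\varepsilon).
\]
The matrix in parentheses is at least $\lambda-\sigma\ge1$, and
$\mathsf m(0)=0$. Hence $|\mathsf m|+|U|\le\varepsilon$, which also gives the
bound on $\mathsf e$.

Finally, $\|e^{\Phi/2}\iota\wo\|\le e^{R^2/800}(C\alpha N(\wo))^{1/2}\le
\varepsilon$. The other terms of $\cR_1$ are controlled by the Gaussian decay of
$G$ and $\bar w$.
\end{proof}

\subsection{The energy estimate}

\begin{proposition}\label{core}
If $\eta$ is small enough, then \eqref{boot} implies
\[
\|f(t)\|\le C(1+\|w_0\|_X)e^{-ct}+C\alpha^{-1/3}.
\]
\end{proposition}

\begin{proof}
By \eqref{weq}, \eqref{conj} and \eqref{cancel},
\[
\partial_tf+Lf+a\partial_\theta Hf=F_1+\dots+F_6,
\]
where
\begin{align*}
F_1&=e^{\Phi/2}(\cL w-\mathsf e\cdot\nabla w)+Lf
+\tfrac12(\partial_t\Phi_1+S\cdot\nabla\Phi_1)f,\\
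F_2&=-S\cdot\nabla f-\kappa\big(1+\tfrac18\cos2\theta\big)f,\\
F_3&=ah\big(e^{\Phi_1/2}\partial_\theta Kw_\perp
-\partial_\theta K(hf_\perp)\big),\\
F_4&=-e^{\Phi/2}v\cdot\nabla\bar w,\qquad
F_5=-e^{\Phi/2}(\bar v+v)\cdot\nabla w,\qquad
F_6=e^{\Phi/2}(\cR_0+\cR_1).
\end{align*}
We bound each term against a general function $g$, and then against $f$. Put
$z=\|\mu^{1/2}f_\perp\|$.

\emph{The term $F_1$.} Integration by parts gives
\[
\la e^{\Phi/2}\cL w,g\ra=-\int\big(\nabla f+\tfrac x4f-\tfrac12f\nabla\Phi_1\big)
\cdot\big(\nabla g+\tfrac x4g+\tfrac12g\nabla\Phi_1\big)dx .
\]
Without $\Phi_1$, the right side is $-\la Lf,g\ra$. By \eqref{small},
$|\mathsf e|\le C\alpha^{-1}\la r\ra$ and $|\partial_t\Phi_1|\le\varepsilon$.
Hence \eqref{Phi1} gives, for large $\alpha$,
\[
|\la F_1,g\ra|\le C\eta^2\|f\|_*\|g\|_*,
\]
with $C$ independent of $\eta$. We now fix $\eta$ so that $C\eta^2\le c_0/4$.

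\emph{The term $F_2$.} Clearly $|\la F_2,g\ra|\le C\|f\|_*\|g\|_*$ and
$\la F_2,f\ra\le0$.

\emph{The term $F_3$.} By \eqref{Phi1} and \eqref{close}, $\|F_3\|\le C\|f\|$.
Since $\partial_\theta K$ is skew-symmetric,
\[
\la F_3,f\ra=a\int(e^{\Phi_1}-1)(x\cdot v_\perp)w\,dx\le C\|v_\perp\|\,\|f\| .
\]

\emph{The term $F_4$.} The velocity $v-v_\perp$ is azimuthal and bounded by
$C\|w\|$. So $\|F_4\|\le C\|f\|$. The function $(v-v_\perp)\cdot\nabla\bar w$
has zero angular mean. Replacing $e^{\Phi/2}$ by $e^{s/2}$ in this part of $F_4$
costs $C\alpha^{-1}\|f\|$ in $L^2$. Together with \eqref{close}, we get
\[
\la F_3+F_4,f\ra\le C\|f\|\,\|f_\perp\|+C\alpha^{-1}\|f\|^2 .
\]

\emph{The term $F_5$.} By \eqref{tail},
$|\la F_5,g\ra|\le C\alpha^{1/7}\|f\|_*\|g\|$. Next,
$\la F_5,f\ra=\frac12\int(\bar v+v)\cdot\nabla\Phi\,f^2dx$. The function
$x\cdot(\bar v+v)$ has zero angular mean, and
$|\nabla\Phi_1|\le C\alpha^{-1/2}\la r\ra^2$. Hence
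\[
\la F_5,f\ra\le C\alpha^{1/7}\|f\|_*\|f_\perp\|+C\alpha^{1/7-1/2}\|f\|_*^2 .
\]

\emph{The term $F_6$.} The smooth function $\cR_0$ has zero angular mean. In
particular it vanishes at the origin, so $\mu^{-1/2}\cR_0/h\in L^2$. By
\eqref{Phi1} and \eqref{small},
\[
|\la F_6,g\ra|\le C\|\mu^{1/2}g_\perp\|+C\alpha^{-1}\|g\| .
\]

By \eqref{close} and \eqref{small}, we also have
$|\la f,h\ra|+|\la f,xh\ra|\le C\alpha^{-1}\|f\|+\varepsilon$. Put
\[
\mathcal D=\alpha^{1/7}\|f\|_*\|f_\perp\|+z+\alpha^{-2}.
\]
Taking $g=f$ and using \eqref{coer}, we obtain
\[
\frac12\frac d{dt}\|f\|^2\le-\frac{c_0}2\|f\|_*^2+C\mathcal D .
\]
Taking $g=\cM f$ with $\ell=\alpha^{1/3}$, and using Proposition \ref{mult}, we
obtain
\[
\frac12\frac d{dt}\la\cM f,f\ra\ge c\alpha^{2/3}z^2-C\|f\|_*^2-C\mathcal D .
\]
For a small constant $\delta_0>0$, the functional
$\mathcal E=\|f\|^2-\delta_0\la\cM f,f\ra$ is comparable to $\|f\|^2$, and
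\[
\dot{\mathcal E}+c\big(\|f\|_*^2+\alpha^{2/3}z^2\big)\le C\mathcal D .
\]
By \eqref{interp} and Young's inequality, for every $\delta>0$,
\[
\mathcal D\le\delta\big(\|f\|_*^2+\alpha^{2/3}z^2\big)
+C_\delta\big(\alpha^{4/7}z^2+\alpha^{-2/3}\big).
\]
Since $4/7<2/3$, we conclude that
$\dot{\mathcal E}+c\,\mathcal E\le C\alpha^{-2/3}$. Finally
$\|f(0)\|\le C(1+\|w_0\|_X)$, because $\Phi\le s$.
\end{proof}

\section{\textbf{Space-time estimates for the leaked vorticity}}\label{S5}

By \eqref{apriori} and Lemma \ref{conseq}, the assumptions \eqref{boot} imply
\begin{equation}\label{drift}
\begin{gathered}
\big|\bb-\beta(t)v^G+Bx\big|\le\alpha^{1/6}+\alpha^{-1/2}|x_2|,\\
\vartheta\alpha\le\beta\le\alpha+\alpha^{1/6},\qquad|\dot\beta|\le1 .
\end{gathered}
\end{equation}
In this section we use only \eqref{drift}. By the choice of $M$, and because
$v^G$ is azimuthal, it gives
\begin{align}
|\bb_2-\sigma x_2|&\le\tfrac\sigma2|x_2|&&\text{if }|x_2|\ge M\sqrt\alpha,
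\label{far}\\
|\bb\cdot x|&\le|x|\big(\lambda|x|+2\alpha^{1/6}\big)
&&\text{if }|x|\le2\sqrt\alpha .\label{near}
\end{align}

\begin{proposition}\label{decay}
Let $\delta>0$, and let $\alpha$ be large in terms of $\delta$. Assume
\eqref{drift} on $[t_0,t]$.
\begin{enumerate}
\item[(a)] If $\partial_tg=\cA^*g-\iota g$, then
$N(g(t))\le2\exp\big(-(t-t_0)e^{-\delta\alpha}\big)N(g(t_0))$.
\item[(b)] If $\partial_tg=\cA^*g$, then
$N(g(t))\le2\exp\big(-(t-t_0)e^{-(V_*+\delta)\alpha}\big)N(g(t_0))$.
\end{enumerate}
\end{proposition}

Let $\mathsf X$ solve $d\mathsf X=\bb\,dt+\sqrt2\,dW$ with $\mathsf X_{t_0}=x$,
where $W$ is a planar Brownian motion. Define
\[
\mathcal F=\{|x_2|\ge2M\sqrt\alpha\},\qquad\mathcal C=\{|x|\le R/20\}.
\]

\subsection{Hitting probabilities}

\begin{lemma}\label{hit}
For every $\delta>0$ there is $T_\delta$ such that the following holds for large
$\alpha$, uniformly in $t_0$ and $x$. Assume \eqref{drift} on
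$[t_0,t_0+T_\delta]$. Within the time $T_\delta$, the process $\mathsf X$ hits
$\mathcal C\cup\mathcal F$ with probability at least $e^{-\delta\alpha}$. It hits
$\mathcal F$ with probability at least $e^{-(V_*+\delta)\alpha}$.
\end{lemma}

\begin{proof}
Let $\beta_0=\beta(t_0)$, $Y=\mathsf X/\sqrt{\beta_0}$ and
$M'=1+2M/\sqrt\vartheta$. If $\mathsf X\notin\mathcal F$, then $|Y_2|\le M'$. If
$|Y_2|\ge M'-1$, then $\mathsf X\in\mathcal F$. Fix $\rho\in(0,\eta/40)$, so that
$|Y|\le\rho$ implies $\mathsf X\in\mathcal C$. On bounded time intervals and in
the region $\{|y|\ge\rho/4,\ |y_2|\le M'+1\}$, the drift of $Y$ is $b+o(1)$, by
\eqref{drift}.

Let $\gamma$ be a path in $\{|y|\ge\rho/2,\ |y_2|\le M'\}$ which starts at the
current position of $Y$ and has bounded duration and action. We claim that
\begin{equation}\label{tube}
\mathbb P\big(\sup|Y-\gamma|\le\rho/4\big)\ge e^{-\beta_0I(\gamma)-o(\alpha)},
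\end{equation}
uniformly in such paths. To see this, use Girsanov's theorem to pass to a
measure $\mathbb Q$ under which $Y$ has the additional drift
$q=\dot\gamma-b(\gamma)$. The noise in $Y$ has size $\sqrt{2/\beta_0}$, and $b$
is Lipschitz on the tube. By Gr\"onwall's lemma, the event in \eqref{tube} has
$\mathbb Q$-probability $1-o(1)$. Moreover
\[
\frac{d\mathbb P}{d\mathbb Q}
=\exp\Big(-\beta_0I(\gamma)-\sqrt{\beta_0/2}\int q\cdot d\tilde W\Big),
\]
with $\tilde W$ a $\mathbb Q$-Brownian motion. The stochastic integral has
bounded variance, so \eqref{tube} follows.

Let $\delta'>0$. By \eqref{tube} and Lemma \ref{paths}(i), from $|Y|\ge\rho$ the
process reaches $\{|Y|=\rho\}$ or $\mathcal F$ in a bounded time, with
probability at least $e^{-2\delta'\alpha}$. This proves the first assertion.

From $|Y|<\rho$, the process reaches $\{|Y|=\rho\}$ within time $1$ with
probability at least $e^{-C\rho^2\alpha}$. Indeed, by \eqref{near} and It\^o's
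formula, until that happens
\[
|\mathsf X_{t_0+t}|\ge\sqrt2\,W'_t-C\rho\sqrt\alpha\,t
\]
for a real Brownian motion $W'$. From $|Y|=\rho$, with $\rho$ small, Lemma
\ref{paths}(ii) and \eqref{tube} show that the process reaches $\mathcal F$ in a
bounded time with probability at least $e^{-(V_*+2\delta')\alpha}$. The strong
Markov property gives the second assertion, once $\delta'$ and $\rho$ are small
in terms of $\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
We prove (a). Let $\mathsf K_t=\exp(-\int_{t_0}^t\iota(\mathsf X))$. By the
Feynman--Kac formula, it suffices to bound
$\mathbb E[\mathsf K_t\varpi(\mathsf X_t)]$ in terms of $\varpi(x)$.

By \eqref{far}, $\cA\varpi\le-\frac\sigma4\varpi$ on $|x_2|>M\sqrt\alpha$. The
kinks of $\varpi$ are concave. So the It\^o--Tanaka formula gives
\begin{equation}\label{ito}
\mathbb E[\mathsf K_t\varpi(\mathsf X_t)]\le\varpi(x)
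-c\,\mathbb E\int_{t_0}^t\mathsf K\,(\varpi\1_{\mathcal G})(\mathsf X)\,dt',
\end{equation}
where $\mathcal G=\{|x|\le R/10\}\cup\{|x_2|>M\sqrt\alpha\}$.

There is $t_*>0$, independent of $\alpha$, with the following property. Starting
in $\mathcal C\cup\mathcal F$, with probability at least $1/2$ the process stays
in $\mathcal G$ for a time $t_*$, and $\varpi(\mathsf X)$ stays above half of its
starting value. Indeed, by \eqref{far}, $|\mathsf X_2|$ changes by at most a
quarter in a short time when the process starts in $\mathcal F$. When it starts
in $\mathcal C$, apply It\^o's formula to $|\mathsf X|^2$ and use \eqref{near}.

If $x\notin\mathcal C\cup\mathcal F$, we first apply Lemma \ref{hit}, with
$\delta/2$ in place of $\delta$. At the hitting time we have $\varpi\ge1/2$ and
$\mathsf K\ge e^{-T_{\delta/2}}$. In both cases, at $t=t_0+T_{\delta/2}+t_*$ the
right side of \eqref{ito} is at most
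$(1-c_\delta e^{-\delta\alpha/2})\varpi(x)$. At every earlier time it is at most
$\varpi(x)$. Iterating proves (a).

For (b), take $\mathsf K=1$ and $\mathcal G=\{|x_2|>M\sqrt\alpha\}$, replace
$\mathcal C\cup\mathcal F$ by $\mathcal F$, and use the second assertion of
Lemma \ref{hit}.\qed

\section{\textbf{Nonlinear metastability}}\label{S6}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
\emph{Step 1: the bootstrap.} The three inequalities in \eqref{boot} are strict
at $t=0$, and the quantities involved are continuous in time. Let
$T\in(0,\infty]$ be the largest time up to which they hold. Proposition
\ref{core} gives $\|f\|\le C\alpha^{1/8}$, which improves the second one. Next
apply Duhamel's formula to the second equation of \eqref{split}. Proposition
\ref{decay}(a) with $\delta=\eta^2/100$, together with \eqref{tail}, gives
\[
N(\wo(t))\le2e^{\delta\alpha}\sup_{t'\le t}\|\kappa\wi(t')\|_{L^1}
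\le2e^{-0.09R^2}.
\]
This improves the third one. Hence $\beta(T)=\vartheta\alpha$ if $T$ is finite.

We have $\omega=\beta G+\bar w+w+\wo$. By \eqref{boot} and \eqref{apriori},
$\wo$ is exponentially small in $L^1\cap L^2$ on $|x_2|\le\alpha$. So
\eqref{shape} follows from Proposition \ref{core}. The bound on $\dot\beta$ is
in \eqref{small}.

\emph{Step 2: the upper bound on $T$.} For $t<T$, \eqref{tail} gives
\[
N(\omega(t))\ge N(\wi)-N(\wo)\ge\beta-o(1)\ge\vartheta\alpha/2 .
\]
On the other hand, Proposition \ref{decay}(b) gives
$N(\omega(t))\le4\alpha\exp(-te^{-(V_*+\delta)\alpha})$. Therefore
$T\le Ce^{(V_*+\delta)\alpha}$, for every $\delta>0$ and all large $\alpha$. In
particular $T$ is finite.

\emph{Step 3: the lower bound on $T$.} Fix $\delta\in(0,V_*/8)$, and let $\phi$
and $E$ be as in Lemma \ref{subsol}. Let $T'\le T$ be the largest time up to
which $|\beta-\alpha|\le1$. Write $y=x/\sqrt\alpha$. For $t\le T'$ and $y\in E$,
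\eqref{drift} gives
\[
\cA e^{\alpha\phi(y)}
=\alpha e^{\alpha\phi}\big(|\nabla\phi|^2+b\cdot\nabla\phi+o(1)\big)\le0 .
\]

Put $A_1=e^{2\delta\alpha}$ and $A_2=e^{(V_*-2\delta)\alpha}$. Choose a
nondecreasing $C^2$ function $\Xi$ on $[0,\infty)$ such that:
\begin{itemize}
\item $\Xi=0$ on $[0,A_1]$;
\item $\Xi''\le C/A_1$ on $[A_1,2A_1]$, and $\Xi''\le0$ on $[2A_1,\infty)$;
\item $\Xi$ equals a constant at least $A_2/4$ on $[A_2,\infty)$.
\end{itemize}
The function $\varphi=\Xi(e^{\alpha\phi(y)})$ vanishes where $V(y)<\delta$. It is
a constant at least $A_2/4$ where $V(y)>V_*-\delta$. Thus
$\cA\varphi\le C_\delta\alpha A_1$ everywhere.

Split $\tilde\omega=\tilde\omega_1+\tilde\omega_2$, where $\tilde\omega_1$ solves
the same linear equation with initial value $|\omega_0|\1_{\{V(y)<\delta\}}$.
The set $\{V<\delta\}$ contains a disc around the origin. So $\tilde\omega_2$
has mass at most $e^{-c_\delta\alpha}$, by \eqref{data}. Moreover
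$\int\varphi\tilde\omega_1\,dx$ vanishes at $t=0$, and its derivative is at most
$C_\delta\alpha^2A_1$. Hence, for $t\le T'$,
\[
\int_{V(y)>V_*-\delta}\tilde\omega\,dx
\le e^{-c_\delta\alpha}+C_\delta\alpha^2t\,e^{-(V_*-4\delta)\alpha}.
\]
On the complementary set we have $|y_2|\le M$, by Lemma \ref{flow}, so
$\varpi=1$ there. Recall that $|\wo|\le\tilde\omega$ and
$\alpha-\beta=\int\wo dx$. For $t\le\min(T',e^{(V_*-5\delta)\alpha})$ we conclude
that
\[
|\alpha-\beta|\le\|\wo\|_{L^1}\le e^{-c'_\delta\alpha}.
\]
At time $T'$ we have $|\alpha-\beta|=1$. Therefore
$T\ge T'>e^{(V_*-5\delta)\alpha}$.

Since $\delta$ is arbitrary, Steps 2 and 3 prove \eqref{life}. The last
displayed bound and Proposition \ref{core} prove Theorem \ref{T3}. Theorem
\ref{T0} is a summary of these statements.
\end{proof}

\appendix
\section{Elementary estimates}

The first lemma was used in Section \ref{S3}.

\begin{lemma}\label{oneD}
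\begin{enumerate}
\item[(i)] There is $\theta_0<1$ such that, with $s=e^{2\xi}/4$, every
$\psi\in H^1(\R)$ satisfies
\[
\int\frac{s^4}{e^s-1-s}|\psi|^2d\xi\le\theta_0\int(|\psi'|^2+4|\psi|^2)\,d\xi .
\]
\item[(ii)] With $P=2(e^s-1-s)/s^2$, every $j\in C_c^\infty(0,\infty)$ satisfies
\[
\int P|\partial_sj|^2ds\ge\frac{3\pi}{16}\int|j|^2ds .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\xi_0$ correspond to $s=3$. Expanding
$\int|\psi'+2\tanh(\xi-\xi_0)\psi|^2\ge0$ gives
\[
\int(|\psi'|^2+4|\psi|^2)\,d\xi\ge6\int\frac{|\psi|^2}{\cosh^2(\xi-\xi_0)}d\xi
=\int\frac{72s}{(s+3)^2}|\psi|^2d\xi .
\]
So it suffices to show that $s^3(s+3)^2\le72\theta_0(e^s-1-s)$. Replace $e^s$ by
its Taylor polynomial of degree seven. For $\theta_0=1$, the right side minus
the left side becomes
\[
s^2\Big(36-3s^2+\frac{s^4}{10}\Big)
+s^3\Big(3-\frac25s^2+\frac{s^4}{70}\Big).
\]
Both brackets are quadratics in $s^2$ with negative discriminant. This remains
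true for $\theta_0<1$ close to $1$.

(ii) Since $P=2\int_0^1(1-y)e^{sy}dy$, we have
\[
Pe^{-s/2}=2\int_0^{1/2}(\cosh sy-2y\sinh sy)\,dy
\ge2\int_0^{1/2}\sqrt{1-4y^2}\,dy=\frac\pi4 .
\]
Let $t=e^{-s/2}$. The function $j_0=t(1-t)(2-t)$ is positive on $(0,1)$, and
$-\partial_t^2j_0/j_0=6/(t(2-t))\ge3/t$. Hence
$\int_0^1|\partial_tj|^2dt\ge3\int_0^1|j|^2dt/t$. Therefore
\[
\int P|\partial_sj|^2ds\ge\frac\pi8\int_0^1|\partial_tj|^2dt
\ge\frac{3\pi}8\int_0^1\frac{|j|^2}t\,dt=\frac{3\pi}{16}\int|j|^2ds .\qedhere
\]
\end{proof}

The remaining lemmas concern the field \eqref{bdef}. Its flow $\Gamma_t$ on
$\R^2\setminus\{0\}$ is complete, since $|y\cdot b|\le\lambda|y|^2$. Let
$\mathcal B$ be the set of points whose orbit tends to $0$. Let $\mathcal O$ be
the set of points along whose orbit $|y_2|\to\infty$.

\begin{lemma}\label{flow}
\begin{enumerate}
\item[(i)] The sets $\mathcal B\cup\{0\}$ and $\mathcal O$ are open, and
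$\mathcal B\subset\{|y_2|<M\}$. Every orbit outside $\mathcal B\cup\mathcal O$
accumulates at $y_*$ or at $-y_*$. Both points lie in the closure of
$\mathcal O$.
\item[(ii)] With $V(0)=0$, the function $V$ is continuous on $\R^2$ and locally
Lipschitz away from $0$. It satisfies $|\nabla V|^2+b\cdot\nabla V\le0$ almost
everywhere.
\item[(iii)] We have $1/(320\lambda)\le V_*<\infty$. For $v_0<V_*$, the set
$\{V\le v_0\}$ is a compact subset of $\mathcal B\cup\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\varrho=|y|^2e^{2\pi\lambda y_1y_2}$ is a first integral of
$b+y/2$. On the disc $D=\{|y|^2\le1/(2\pi\lambda)\}$ we therefore have
\begin{equation}\label{rho}
b\cdot\nabla\varrho=-\varrho(1+2\pi\lambda y_1y_2)\le-\varrho/2,\qquad
|\nabla\varrho|^2\le9\varrho^2/|y|^2\le15\varrho .
\end{equation}
So the origin is asymptotically stable. Next, $y_2b_2\ge\frac\sigma2y_2^2$ for
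$|y_2|\ge M$, and $y_1b_1\le-\frac12y_1^2$ for $|y_1|\ge1$. Hence $\mathcal O$ is
open and contains $\{|y_2|\ge M\}$. Every orbit outside
$\mathcal B\cup\mathcal O$ stays in a compact subset of $\R^2\setminus\{0\}$.

The flux of $b$ through a simple closed curve is minus the enclosed area, so
there is no periodic orbit. By the Poincar\'e--Bendixson theorem, an orbit
outside $\mathcal B\cup\mathcal O$ accumulates at a zero of $b$. Apply this to an
orbit in $\partial\mathcal O$, which is nonempty, closed and invariant. It
follows that one zero lies in $\partial\mathcal O$. So does the other, because
$b$ is odd.

(ii) The backward solution of $\dot\gamma=b(\gamma)+(\lambda+1)\gamma$ through
$y$ satisfies $|\gamma(t)|\le e^t|y|$. Thus
$V(y)\le(\lambda+1)^2|y|^2/8$. Appending short segments to a path shows that $V$
is locally Lipschitz away from $0$. It also shows that
$q\cdot\nabla V\le\frac14|q-b|^2$ for every $q\in\R^2$, at each point of
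differentiability. Take $q=b+2\nabla V$.

(iii) If $|\nabla\phi|^2+b\cdot\nabla\phi\le0$ along a path $\gamma$, then
$\frac d{dt}\phi(\gamma)\le\frac14|\dot\gamma-b(\gamma)|^2$. By \eqref{rho} this
applies to $\phi=\varrho/30$ on $D$. Since $y_*\notin D$, we get
$V_*\ge e^{-1/2}/(60\pi\lambda)\ge1/(320\lambda)$. It also applies to
$\phi=y_1^2/4$ on $|y_1|\ge1$, so $V\ge(y_1^2-1)/4$.

A path from $0$ to a point $y\notin\mathcal B\cup\{0\}$ meets the boundary of
$\mathcal B\cup\{0\}$. By (i), the orbit of a boundary point accumulates at $y_*$
or $-y_*$. Since $V$ does not increase along orbits, $V(y)\ge V_*$. The
compactness of $\{V\le v_0\}$ follows.
\end{proof}

\begin{lemma}\label{paths}
Let $\delta>0$ and $M'>M$, and let $\rho>0$ be small enough. There is $T_0$ such
that the following paths exist, with duration at most $T_0$, inside
$\{|y|\ge\rho/2,\ |y_2|\le M'\}$.
\begin{enumerate}
\item[(i)] From every $y$ with $|y|\ge\rho$ and $|y_2|\le M'$, a path of action
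at most $\delta$ which ends on $\{|y|=\rho/2\}\cup\{|y_2|=M'\}$.
\item[(ii)] From every $y$ with $|y|=\rho$, a path of action at most
$V_*+\delta$ which ends on $\{|y_2|=M'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All paths are stopped when they first meet their target.

(i) If $y\in\mathcal B\cup\mathcal O$, follow its orbit. Otherwise follow the
orbit until it is very close to $\pm y_*$, move along a short segment into
$\mathcal O$, and follow the flow again. The action can be made at most
$\delta/2$. After adding a short initial segment, the same path serves all
points near $y$. This gives a uniform duration on compact sets.

For large $|y_1|$, take $\gamma_1=e^{-(1+\lambda)t/2}y_1$ and
$\dot\gamma_2=\sigma\gamma_2\pm\sqrt\delta\,\1_{\{t\le1\}}$, with the sign of
$y_2$. This path reaches $|y_2|=M'$ in a time bounded independently of $y$. Its
action is at most $\delta/2+O(|y_1|^{-2})$.

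(ii) Take a path from $0$ to $y_*$ of action at most $V_*+\delta/3$. Continue it
by a short segment into $\mathcal O$, and then by the flow. Keep the part after
its last visit to the circle $|y|=\rho$. Any point of this circle is joined to
the place of that visit by solving $\dot\gamma=\gamma^\perp/(2\pi\rho^2)$, with
action $O(\rho^4)$.
\end{proof}

\begin{lemma}\label{subsol}
Let $0<\delta<V_*/2$ and $E=\{\delta\le V\le V_*-\delta\}$. There is
$\phi\in C^\infty(\R^2)$ such that $|\phi-\min(V,V_*)|<\delta$ on $\R^2$ and
$|\nabla\phi|^2+b\cdot\nabla\phi<0$ on $E$.
\end{lemma}

\begin{proof}
By Lemma \ref{flow}, $E$ is a compact subset of $\mathcal B$. For large $T_1$,
the function $\phi_1(y)=\int_0^{T_1}|\Gamma_ty|^2dt$ satisfies
\[
b\cdot\nabla\phi_1=|\Gamma_{T_1}y|^2-|y|^2<0\quad\text{on }E .
\]
So a small multiple of $\phi_1$, suitably cut off, is a function
$\phi_2\in C_c^\infty$ which satisfies the strict inequality near $E$.

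The map $q\mapsto|q|^2+b\cdot q$ is convex. Hence, for small $\tau>0$, the
function $(1-\tau)\min(V,V_*)+\tau\phi_2$ satisfies the inequality almost
everywhere near $E$, with a negative constant on the right. By Jensen's
inequality and the continuity of $b$, a mollification of this function at a
small enough scale has the required properties.
\end{proof}

\end{document}
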